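\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\dbar}{\bar\partial}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\E}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\bA}{\mathbf A}
\newcommand{\bd}{\mathbf d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sz}{\mathsf z}
\newcommand{\st}{\mathsf t}
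\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ang}[1]{\langle#1\rangle}

\title{Finite time bubbling for the Yang-Mills-Higgs-Schr\"odinger flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Yang-Mills-Higgs-Schr\"odinger (YMHS) flow forms singularities in finite time from smooth data. This happens over every closed Riemann surface and in every homotopy class of sections, whenever the Hamiltonian action on the compact K\"ahler fiber is nontrivial or, more generally, the fiber is uniruled. Rational curves bubble off at any prescribed finite set of points, at the scale $(T-t)/|\log(T-t)|^2$, while the curvature stays bounded. No symmetry is assumed. For the trivial group we obtain finite time blow-up of the Schr\"odinger flow from any closed Riemann surface into any uniruled compact K\"ahler manifold.
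\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The YMHS flow and examples}

Let $(\Si,\omega,g,j)$ be a closed Riemann surface with a conformal metric, and let $\mathcal P\to\Si$ be a principal bundle with compact connected structure group $G$. Assume that $G$ acts by holomorphic isometries on a compact connected K\"ahler manifold $(M,\Omega,h,J)$, with moment map $\mu$, and fix a central element $c\in\mathfrak g$. A connection $A$ on $\mathcal P$ and a section $\phi$ of $\mathcal F=\mathcal P\times_GM$ have the Yang-Mills-Higgs energy
\[
\E(A,\phi)=\frac12\int_\Si\big(|D_A\phi|^2+|F_A|^2+|\mu(\phi)-c|^2\big)\,dx.
\]
Its Hamiltonian flow is the \emph{Yang-Mills-Higgs-Schr\"odinger (YMHS) flow} of Chen and Song \cite{CS},
\begin{equation}\label{YMHS}
\begin{cases}
\p_tA=j(D_A^*F_A+\phi^*D_A\phi),\\
\p_t\phi=-J\big(D_A^*D_A\phi+(\mu(\phi)-c)\n\mu(\phi)\big).
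\end{cases}
\end{equation}
They showed that smooth data determine a unique smooth solution for a short time. This paper asks whether that solution always exists for all time. The question includes the following cases.
\begin{itemize}
\item \textbf{The Schr\"odinger flow.} For trivial $G$, the system is the equation
\begin{equation}\label{SF}
\p_t\phi=J\tau(\phi)
\end{equation}
for maps $\phi:\Si\to M$. It is energy critical, and for $M=\mathbb S^2$ it is the undamped Landau-Lifshitz equation.
\item \textbf{The gauged Landau-Lifshitz system.} Here $U(1)$ acts on $\mathbb S^2$ by rotations.
\item \textbf{Non-Abelian gauged sigma models.} Typical fibers are projective spaces, Grassmannians and flag manifolds with their natural unitary actions.
\end{itemize}

\subsection{Related works}

The local theory of \eqref{SF} for K\"ahler targets is due to Ding and Wang \cite{DW}. In his list of problems, Ding \cite{Ding} predicted finite time singularities for domains of dimension at least two. For $1$-equivariant maps $\R^2\to\mathbb S^2$, Merle, Rapha\"el and Rodnianski \cite{MRR} constructed smooth solutions which concentrate at the scale $(T-t)/|\log(T-t)|^2$. In the same class, Perelman \cite{Pe} found a continuum of polynomial rates, and Jendrej, Xu, Yuan and Zhao \cite{JXYZ} recently obtained the higher quantized rates. All three constructions use the reduction to a radial problem and the explicit harmonic map. We know of no construction of bubbling for \eqref{SF} without symmetry or on a general closed surface.

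More is known in the presence of dissipation. The rate above was found formally for the harmonic map heat flow by van den Berg, Hulshof and King \cite{BHK}. D\'avila, del Pino and Wei \cite{DPW} constructed solutions of that flow, with target $\mathbb S^2$, which blow up at prescribed points. Wei, Zhang and Zhou \cite{WZZ} did the same for the Landau-Lifshitz-Gilbert equation. Their proof needs positive damping, and they point out that its estimates appear difficult to make uniform as the damping vanishes.

For the YMHS flow with the noncompact linear fiber $\C$ and $G=U(1)$, Demoulini \cite{De} proved global existence. For compact fibers with a nontrivial action, we are not aware of a result beyond the local theory of \cite{CS}.

\subsection{Main results}

A \emph{rational curve} is a nonconstant holomorphic map $\CP\to M$. The manifold $M$ is \emph{uniruled} if it is covered by rational curves. For example, all Fano manifolds are uniruled \cite{Mo,Ko}.

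\begin{thm}\label{main1}
Suppose that $G$ acts nontrivially on $M$, or that $M$ is uniruled. Then for every $\Si$, $\mathcal P$ and $c$, and in every homotopy class of sections of $\mathcal F$, there are smooth initial data for which the YMHS flow \eqref{YMHS} blows up in finite time.
\end{thm}

Thus global regularity fails for every compact fiber which is actually coupled to the gauge field. To describe the singularities, call a rational curve $f$ \emph{standard} if
\begin{equation}\label{standard}
f^*TM\cong\mathscr O(2)\oplus\mathscr O(1)^{k-1}\oplus\mathscr O^{n-k}
\end{equation}
for some $1\le k\le n=\dim_\C M$. Standard curves exist under the hypothesis of Theorem~\ref{main1}; see Lemma~\ref{l:curve}.

\begin{thm}\label{main2}
Let $f_1,\dots,f_l$ be standard rational curves in $M$, let $x_1,\dots,x_l\in\Si$ be distinct points, let $(A_*,\phi_*)$ be a smooth pair, and let $\ep>0$. There exist $T\in(0,\ep)$ and a smooth solution $(A,\phi)$ of \eqref{YMHS} on $\Si\times[0,T)$ with the following properties, where
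\[
\lambda(t)=\frac{T-t}{|\log(T-t)|^2}.
\]
\begin{itemize}
\item[$(1)$] Fix a conformal coordinate centered at $x_i$ which is isometric at $x_i$. In a suitable time-independent trivialization of $\mathcal P$, and for some $y_i\in\C$,
\[
\phi(\lambda(t)y,t)\to f_i(y-y_i)\quad\text{in }C^\infty_{loc}(\C)\quad\text{as }t\to T.
\]
The norm $\norm{D_A\phi(t)}_{L^\infty}$ is comparable to $\lambda(t)^{-1}$, while $\norm{F_A(t)}_{L^\infty}$ is bounded.
\item[$(2)$] As $t\to T$, the solution converges smoothly away from $x_1,\dots,x_l$ to a pair $(A_T,\phi_T)$ of class $H^1$. This pair equals $(A_*,\phi_*)$ outside the $\ep$-discs about the $x_i$, and it is $\ep$-close to $(A_*,\phi_*)$ in $H^1$.
\item[$(3)$] For all $t<T$,
\[
\E(A(t),\phi(t))=\E(A_T,\phi_T)+\sum_{i=1}^l\int_{\CP}f_i^*\Omega.
\]
\end{itemize}
\end{thm}

\begin{cor}\label{main3}
Let $M$ be a uniruled compact K\"ahler manifold, with any K\"ahler metric. On every closed Riemann surface, the Schr\"odinger flow \eqref{SF} has smooth solutions which blow up in finite time at any prescribed finite set of points. For the unit sphere $\mathbb S^2$, there are such solutions of degree one, with one blow-up point and energy less than $4\pi+\ep$.
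\end{cor}

\begin{rmk}
The rate in Theorem~\ref{main2} is that of \cite{MRR}. In contrast with \cite{MRR,JXYZ}, we make no assertion about the codimension of the set of blow-up data, and we do not treat the higher rates.
\end{rmk}

The proof has two parts. We first construct a solution up to an error which vanishes to infinite order at time $T$. At the scale $\lambda$ we invert the Jacobi operator of the rational curve. By \eqref{standard} this takes two Cauchy transforms, so neither a formula for the bubble nor a separation of variables is needed. At the scale $\sqrt{T-t}$ we solve the free Schr\"odinger equation in a class of non-oscillating symbols. The two scales are linked by a nonlocal equation on the cone of tangent vectors of rational curves through a point. The connection is recovered from the Bianchi identity by the Poincar\'e lemma in space-time.

We then remove the error by solving backwards from the singular time. The key point is that the part of the curvature term which can increase the $L^2$ norm of a perturbation is bounded by $|\p_A\phi||\dbar_A\phi|$, rather than by $|D_A\phi|^2$. For our approximate solution this product is $O((T-t)^{-1})$, with no logarithmic loss. The linearized flow therefore grows only polynomially, and no coercivity or dispersive estimate is required.

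Several ideas are borrowed. Improving a bubble to high order by alternating model problems comes from Krieger, Schlag and Tataru \cite{KST} and, for Schr\"odinger maps, from \cite{Pe}. Doing so in spaces of conormal functions is in the spirit of Hintz \cite{Hi} and Kadar \cite{Ka}. Our modulation equation is a vector-valued Schr\"odinger analogue of the one in \cite{BHK,DPW}. The backward compactness argument goes back to Merle \cite{Me}, and the $L^2$ estimate uses a linear version of the De Turck gauge of \cite{CS}.

Section~\ref{s:pre} fixes the geometric setting and the symbol classes. Section~\ref{s:model} treats the model problems, and Section~\ref{s:mod} solves the modulation equations. The approximate solution is built in Section~\ref{s:app}. Section~\ref{s:exact} corrects it and proves the main results. Appendix~\ref{a:curve} constructs standard curves, and Appendix~\ref{a:outer} contains the estimates for the free Schr\"odinger equation.

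\section{Preliminaries}\label{s:pre}

\subsection{The reduced flow}

For $\zeta\in\mathfrak g$, let $X_\zeta$ be the induced vector field on $M$. Our conventions are $\n\ang{\mu,\zeta}=JX_\zeta$, $D_A\phi=d\phi+X_A(\phi)$ in a trivialization, and $\dbar_A\phi=\frac12(D_A\phi+J\circ D_A\phi\circ j)$. We set
\[
\p_A\phi=D_A\phi-\dbar_A\phi,\qquad\tau_A(\phi)=-D_A^*D_A\phi,\qquad\Psi=*F_A+\mu(\phi)-c.
\]
We embed $M$ isometrically and equivariantly in some $\R^d$ \cite{MoSc}. We write $\Pi_q$ for the orthogonal projection onto $T_qM$ and $\pi_M$ for the nearest point projection onto $M$.

In a normal frame on $\Si$, put $\psi=D_1\phi+JD_2\phi$. The components of $2\dbar_A\phi$ are $\psi$ and $-J\psi$, and $J\n_1\psi+\n_2\psi=J\tau_A(\phi)-X_{*F_A}$. The form $\n d\mu$ is symmetric and $J$-invariant, so $\n d\mu(\psi,J\psi)=0$. These facts give
\begin{equation}\label{cont}
2*D_A\big(d\mu(\phi)\dbar_A\phi\big)=-d\mu(\phi)\big(J\tau_A(\phi)-X_{*F_A}\big).
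\end{equation}
As in \cite[Section 3]{CS}, we work with the reduced flow
\begin{equation}\label{red}
\begin{cases}
\p_tA=2d\mu(\phi)\dbar_A\phi,\\
\p_t\phi=J\tau_A(\phi)-X_{*F_A}(\phi).
\end{cases}
\end{equation}
By \eqref{cont}, $\Psi$ is independent of $t$. The right-hand sides of \eqref{YMHS} and \eqref{red} differ by $(-D_A\Psi,X_\Psi)$. Hence pulling back by the gauge transformation $\exp(-t\Psi)$ turns solutions of \eqref{red} into solutions of \eqref{YMHS}, and this correspondence is bijective.

For a space-time connection $\bA=A_t\,dt+A$ and a section $\phi$, define the \emph{defects}
\begin{equation}\label{defects}
\begin{aligned}
e&=\p_t\phi+X_{A_t}-J\tau_A(\phi)+X_{*F_A},\\
\ff&=F_{\bA}+(\mu(\phi)-c)\,\omega-2\,dt\wedge d\mu(\phi)\dbar_A\phi.
\end{aligned}
\end{equation}
They are covariant under time-dependent gauge transformations. When $A_t=0$, the system \eqref{red} says that $e=0$ and $\iota_{\p_t}\ff=0$. The Bianchi identity and \eqref{cont} yield
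\begin{equation}\label{bianchi}
D_{\bA}\ff=d\mu(\phi)(e)\,dt\wedge\omega.
\end{equation}

Let $E_m(A,\phi)=\sum_{i\le m-1}\norm{\n_A^iD_A\phi}_{L^2}^2+\sum_{i\le m}\norm{\n_A^i\Psi}_{L^2}^2$.

\begin{thm}[{\cite[Theorems 1.1 and 1.3]{CS}}]\label{t:local}
For smooth data $(A_0,\phi_0)$ there is $T_0>0$, depending only on $E_3(A_0,\phi_0)$ and the geometry, such that \eqref{YMHS} has a unique smooth solution on $[0,T_0]$. On this interval $E_m(A,\phi)\le C(T_0,E_m(A_0,\phi_0))$ for all $m\ge3$.
\end{thm}

The same holds for \eqref{red}. It also holds backwards in time, as one sees by changing the signs of $j,J,\mu,c$. By integrating the equation for $A$, each $C^m$ norm of the solution is bounded on this interval in terms of finitely many derivatives of the data.

\subsection{Standard rational curves}\label{ss:curves}

The next lemma is proved in Appendix~\ref{a:curve}.

\begin{lemma}\label{l:curve}
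If $G$ acts nontrivially on $M$, or if $M$ is uniruled, then $M$ contains a standard rational curve.
\end{lemma}

Fix a standard curve $f$, with affine coordinate $y$, and put $p=f(\infty)$. We write $i$ for $J$, identify $T_pM$ unitarily with $\C^n$, and take Hermitian products to be linear in the first entry. Let $(a_1,\dots,a_n)=(2,1,\dots,1,0,\dots,0)$ be the degrees in \eqref{standard}.

The differential $df$ maps $T\CP$ isomorphically onto the summand $\mathscr O(2)$. Since $H^1(f^*TM\otimes\mathscr O(-1))=0$, the curves near $f$ which send $\infty$ to $p$ form a complex manifold. In it we choose a family $f_\nu$, $\nu=(\nu_2,\dots,\nu_k)$, with $f_0=f$, which is tangent at $\nu=0$ to the sections of the summands $\mathscr O(1)$ vanishing at $\infty$. Put
\[
\sigma_1=\p_yf_\nu,\qquad\sigma_i=\p_{\nu_i}f_\nu\quad(2\le i\le k).
\]
Since $H^1(f^*TM)=0$, generators of the trivial summands extend to holomorphic sections $\sigma_{k+1},\dots,\sigma_n$ of $f_\nu^*TM$. For small $\nu$, the $\sigma_i$ form a frame over $\C$, and the $y^{a_i}\sigma_i$ form a frame near $\infty$.

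Taking constant linear combinations of the $y^{a_i}\sigma_i$, we obtain linear maps $Z(y):\C^n\to T_{f_\nu(y)}M$ such that $Zq$ is a holomorphic section with value $q$ at $\infty$. Let $H_\nu$ be the space of holomorphic sections vanishing at $\infty$. It has the basis $\sigma_1,y\sigma_1,\sigma_2,\dots,\sigma_k$. For $Y\in H_\nu$ put $Y^\infty=\lim_{y\to\infty}yY(y)\in\C^n$.

Let $\sv(\nu)\in\C^n$ be the derivative of $f_\nu$ at $\infty$ with respect to $1/y$, and let $\sv_0=\sv(0)$. The map $(\ell,\nu)\mapsto\ell\,\sv(\nu)$ is an immersion at $(1,0)$. Let $V\subset\C^n$ be its $k$-dimensional tangent space there. Its image contains a graph
\[
\ell(\al)\,\sv(\nu(\al))=\Gamma(\al)=\al+\Gamma^\perp(\al),\qquad\Gamma^\perp(\al)\perp V,
\]
over a small open convex cone $\mathscr C\subset V$ about $\R_+\sv_0$. The maps $\ell$ and $\Gamma$ are holomorphic and homogeneous of degree one, and $\nu$ is homogeneous of degree zero. Moreover $\ell(\sv_0)=1$, and $\Gamma^\perp$ vanishes to second order on $\R_+\sv_0$.

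For paths $\al(t)\in\mathscr C$ and $\xi(t)\in\C$, the modulated bubble is
\begin{equation}\label{bubble}
U(z,t)=f_{\nu(\al)}(y),\qquad y=\frac{z-\xi}{\ell(\al)}.
\end{equation}
Its velocity is $\p_tU=\ell^{-1}(Y_\al(\dot\al)-\dot\xi\sigma_1)$, where
\begin{equation}\label{velocity}
Y_\al(\dot\al)=-d\ell(\dot\al)\,y\sigma_1+\ell\sum_{i=2}^kd\nu_i(\dot\al)\sigma_i\in H_\nu,\qquad Y_\al(\dot\al)^\infty=d\Gamma(\al)\dot\al.
\end{equation}

\subsection{Symbol classes}

From now on the singular time is $t=0$. In a conformal coordinate $z=x^1+ix^2$ and for $t<0$, put
\[
\theta=-t,\qquad s=\log\frac1\theta,\qquad\rho=(|x|^2+\theta^2)^{1/2},\qquad R=(|x|^2+\theta)^{1/2}.
\]
We work on half-balls $\{R<R_0\}$, on which $R^2/2\le\rho\le R$, and we shrink $R_0$ when necessary. Fix a smooth cutoff $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi^c=1-\chi$ and
\[
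\chi_\theta=\chi(|x|^2/\theta),\qquad\chi_0=\chi(|y|),\qquad\chi_\infty=\chi^c(|y|/C_*),
\]
where $C_*\ge1$ is so large that $Z(y)$ is invertible for $|y|\ge C_*$.

If $\sw$ is a product of powers of $\theta,\rho,R$, we write $F=\cO(\sw)$ when, on some half-ball,
\[
|(\theta\p_t)^a(\rho\p_x)^{b}F|\le C_{a,b,\delta}\,\theta^{-\delta}\sw\qquad\text{for all }a,\,b\text{ and }\delta>0.
\]
Thus $\cO$ includes all derivatives and ignores logarithms, whereas $O$ denotes an ordinary bound. Vector fields along maps are measured in $\R^d$. For functions of $t$ alone we use $\theta\p_t=\p_s$, and for functions of $(y,t)$ we use $\theta\p_t$ and $\ang y\p_y$. A \emph{symbol of order $r$} is a function of $y$ with $|\p_y^bF|\le C_b\ang y^{r-|b|}$. For functions defined on $z\ne0$, the class $\cO'$ is defined like $\cO$, with $|z|\p_x$ in place of $\rho\p_x$ and $(\theta|z|)^{-\delta}$ in place of $\theta^{-\delta}$.

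\begin{lemma}\label{l:symbol}
The following statements hold.
\begin{itemize}
\item[$(1)$] Let $\sw$ be a product of powers of $R$ and $\rho$. Suppose $F=\cO(\sw)$ and $\p_tF=\cO(R^{-K})$ for some $K$. Then $|(\rho\p_x)^bF|\le C_{b,\delta}\,\sw\rho^{-\delta}$, and $F(\cdot,t)$ converges smoothly on $x\ne0$ as $t\to0$.
\item[$(2)$] Let $F_j=\cO(R^{N_j})$ with $N_j\uparrow\infty$. There is $F$ with $F-\sum_{j<m}F_j=\cO(R^{N_m-1})$ for all $m$. If also $\p_tF_j=\cO(R^{N_j})$, one can arrange that the time derivative of this difference is $\cO(R^{N_m-3})$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), take $K'$ large. Where $\theta\ge|x|^{K'}$ the bound follows from the definition. Elsewhere, integrate $\p_tF$ from the time $\theta=|x|^{K'}$. For (2), use Borel's construction $F=\sum\chi(R/\ep_j)F_j$. Choose $\ep_j$ so small that the first $j$ of a countable defining family of seminorms of the $j$th term in $\cO(R^{N_j-1})$ are below $2^{-j}$. In the second case, require the same of its time derivative in $\cO(R^{N_j-3})$.
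\end{proof}

\section{The model problems}\label{s:model}

\subsection{The inner problem}

The linearization of the Euclidean tension field at the holomorphic map $f_\nu$ is $L=4\n_y\n_{\bar y}$.

\begin{lemma}\label{l:inner}
Let $g$ be a section of $f_\nu^*TM$ over $\C$ which is a symbol of order $-3/2$. Let $\cY g\in H_\nu$ be the unique element such that $g-\chi_0\cY g$ is $L^2(\C)$-orthogonal to $H_\nu$. Then there is a symbol $\cG g$ of order $1/2$ with
\[
L\,\cG g=g-\chi_0\cY g.
\]
The maps $\cY$ and $\cG$ are linear and continuous, and they depend smoothly on $\nu$.
\end{lemma}

\begin{proof}
We use a standard property of the Cauchy transform. Let $F$ be a scalar symbol of order $r\notin\mathbb Z$, with $\int y^mF=0$ for all integers $0\le m<-r-2$. Then $\p_{\bar y}u=F$ has a solution of order $r+1$ which depends linearly and continuously on $F$. For $r<-1$ this is the Cauchy transform itself, whose kernel is expanded at $y=\infty$. For $r>-1$ one subtracts from the kernel $(y-y')^{-1}$, for $|y'|\ge1$, its Taylor polynomial in $y$ of degree less than $r+1$.

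We may assume $g\perp H_\nu$. The function $\ang{g,\sigma_i}$ has order $-3/2-a_i$, and $\int\bar y^m\ang{g,\sigma_i}=0$ for $m<a_i$. By the conjugate of the statement above, $4\p_y\psi_i=\ang{g,\sigma_i}$ has a solution of order $-1/2-a_i$. The section $\psi$ defined by $\ang{\psi,\sigma_i}=\psi_i$ has order $-1/2$. It satisfies $4\n_y\psi=g$, because the $\sigma_i$ are holomorphic.

Next write $\psi=\sum\psi^i\sigma_i$, where $\psi^i$ has order $a_i-1/2>-1$. Solve $\p_{\bar y}u^i=\psi^i$ with $u^i$ of order $a_i+1/2$, and set $\cG g=\sum u^i\sigma_i$.
\end{proof}

The velocity of the bubble decays only like $1/y$, so Lemma~\ref{l:inner} does not apply to it. We remove this tail as follows. Given $\al,\dot\al,\dot\xi$ and $\beta\in\C^n$, put $b=d\Gamma(\al)\dot\al$ and
\begin{equation}\label{g0}
g_0=Y_\al(\dot\al)-\dot\xi\sigma_1+\tfrac14L\big(\chi_\infty Z\,\bar y\,(\beta-b\log|y|^2)\big).
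\end{equation}

\begin{lemma}\label{l:moments}
The section $g_0$ is a symbol of order $-3/2$ and is linear in $(\dot\xi,\dot\al,\beta)$. There are linear maps $\Xi(\al):V\to\C$ and $\Lambda(\al):V\to V$ such that $\cY g_0$ is the image of
\begin{equation}\label{m}
\fm=\big(\dot\xi-\Xi(\al)\dot\al,\ \ d\Gamma(\al)^*\beta+\Lambda(\al)\dot\al\big)\in\C\oplus V
\end{equation}
under a linear isomorphism. All coefficients are smooth and homogeneous of degree zero in $\al$.
\end{lemma}

\begin{proof}
For a $\C^n$-valued function $u$ we have
\begin{equation}\label{LZ}
L(Zu)=Z\Delta u+4(\n_yZ)\p_{\bar y}u,
\end{equation}
and $\n_yZ$ has order $-2$. Since $\Delta(\bar y\log|y|^2)=4/y$, the terms $Zb/y$ in \eqref{g0} cancel by \eqref{velocity}. This proves the first claim.

For $Y\in H_\nu$, Stokes' theorem gives
\[
\frac14\int\ang{L(\chi_\infty Z\bar y\beta),Y}=\int\p_y\ang{\n_{\bar y}(\chi_\infty Z\bar y\beta),Y}=\pi\ang{\beta,Y^\infty}.
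\]
As $\sigma_1^\infty=0$, the pairing of $g_0$ with $\sigma_1$ has the form $-\norm{\sigma_1}_{L^2}^2(\dot\xi-\Xi\dot\al)$. Its pairing with $Y_\al(v)$, for $v\in V$, is $\pi\ang{d\Gamma(\al)^*\beta,v}$ plus a term linear in $(\dot\xi,\dot\al)$. We eliminate $\dot\xi$ by means of the first pairing. These sections span $H_\nu$, and the lemma follows.
\end{proof}

\subsection{The outer problem}

The next two lemmas are proved in Appendix~\ref{a:outer}.

\begin{lemma}\label{l:outer}
Let $N>0$ be a non-integer and let $F=\cO(R^N/\rho)$ be $\C^n$-valued. Then $(\p_t-i\Delta)u=F$ has a solution near the origin of the form $u=\chi_\theta q(t)+v$, with
\begin{equation}\label{qv}
q=\cO(\theta^{(N+1)/2}),\qquad v=\cO(R^N\rho),\qquad\p_tv=\cO(R^N/\rho).
\end{equation}
\end{lemma}

A \emph{radiation of order $N\ge0$} is a triple $(b,\gamma,w)$ of $\C^n$-valued functions $b(t)$, $\gamma(t)$, $w(z,t)$ such that $b,\gamma=\cO(\theta^{N/2})$ and, for $z\ne0$,
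\begin{equation}\label{rad}
(\p_t-i\Delta)w=-\frac bz,\qquad w=\cO'(R^N|z|),\qquad w-w^{as}=\cO'\Big(\frac{R^N|z|^2}{\sqrt\theta}\Big),
\end{equation}
where
\[
w^{as}=\frac i4\,\bar z\Big(b\log\frac{\theta}{|z|^2}+\gamma\Big).
\]
Radiations of order $N$ form a vector space, which contains those of higher order.

\begin{lemma}\label{l:rad}
Let $N$ be zero or a positive non-integer, and let $m=\lfloor N/2\rfloor$. Let $b=\cO(\theta^{N/2})$ be a smooth integrable function of $s\in\R$ which vanishes for $s\le0$. Then there is a radiation $(b,\cD_mb,w)$ of order $N$, where
\begin{equation}\label{D}
\cD_mb(s)=c_mb(s)+\int_0^\infty\big(b(s-u)-b(s)\big)\frac{e^{-mu}}{e^u-1}\,du-\sum_{j=0}^m\int_0^\infty e^{ju}b(s+u)\,du
\end{equation}
and the $c_m\in\C$ are universal constants.
\end{lemma}

\section{The modulation equations}\label{s:mod}

We now solve $\fm=0$ approximately, where $\fm$ is given by \eqref{m} with
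\begin{equation}\label{beta}
b=\p_t\Gamma(\al),\qquad\beta=\gamma+b\log\frac{\theta}{|\ell(\al)|^2},
\end{equation}
and $(b,\gamma,w)$ is a radiation. With this choice of $\beta$,
\begin{equation}\label{was}
w^{as}(z-\xi,t)=\tfrac i4\,\bar\ell\,\bar y\,(\beta-b\log|y|^2).
\end{equation}

The first integral in \eqref{D} is an unbounded operator. Let $\cD_m^\flat$ be defined like $\cD_m$, with this integral restricted to $u>e^{-s/10}$. For $b$ as in Lemma~\ref{l:rad},
\begin{equation}\label{flat}
\cD_mb-\cD_m^\flat b=\cO(\theta^{N/2+1/10}),\qquad\int_{e^{-s/10}}^\infty\frac{du}{e^u-1}=\frac s{10}+O(1).
\end{equation}

\subsection{The leading order}

\begin{lemma}\label{l:lead}
There are $\al,\xi=\cO(\theta)$ and a radiation $(b,\gamma,w)$ of order $0$, with $b=\p_t\Gamma(\al)$, such that $\fm=\cO(\theta^{1/10})$ and
\begin{equation}\label{sharp}
\begin{gathered}
\al=\theta s^{-2}\big(\sv_0+O(s^{-1/2})\big),\qquad\dot\al=-s^{-2}\big(\sv_0+O(s^{-1/2})\big),\\
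\xi=\theta s^{-2}(y_0+o(1)),\qquad|\dot\xi|+|\beta|\le Cs^{-2},
\end{gathered}
\end{equation}
where $y_0=\Xi(\sv_0)\sv_0$.
\end{lemma}

\begin{proof}
Let $s_0$ be large. Consider continuous $V$-valued functions $h$ which vanish for $s\le s_0$ and satisfy $\norm h:=\sup s^{1/2}|h(s)|\le1$. Define
\[
\dot\al=-\chi^c(s)s^{-2}(\sv_0+h(s)),\qquad\al=-\int_t^0\dot\al\,dt'=-\theta\int_0^\infty e^{-u}\dot\al(s+u)\,du.
\]
Then $\al\in\mathscr C$, and the first line of \eqref{sharp} holds with constants independent of $s_0$. Consequently
\[
\log\frac\theta{|\ell|^2}=s+O(\log s),\qquad d\Gamma^\perp(\al)=O(s^{-1/2}),\qquad\dot\al=-\frac\al\theta+O(s^{-5/2}).
\]
Write $b=\dot\al+b^\perp$. Euler's identity and the second order vanishing of $\Gamma^\perp$ give
\[
b^\perp=d\Gamma^\perp(\al)\dot\al=-\Gamma^\perp(\al/\theta)+O(s^{-3})=O(s^{-3}).
\]
Let $\beta^\flat=\cD_0^\flat b+b\log(\theta/|\ell|^2)$, with components $\beta^\parallel\in V$ and $\beta^\perp\perp V$. By \eqref{flat}, $\beta^\perp=O(s^{-2})$. We wish to solve
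\begin{equation}\label{modeq}
\beta^\parallel+d\Gamma^\perp(\al)^*\beta^\perp+\Lambda(\al)\dot\al=0
\end{equation}
for large $s$.

Multiply \eqref{modeq} by $-s$. The two main terms containing $\sv_0$ cancel, because $s\int_s^\infty u^{-2}du=1$. The equation becomes $h=\mathcal T_1h+\mathcal T_2h+\mathcal R(h)$, where
\[
\mathcal T_1h=s\int_s^\infty\frac{h(u)}{u^2}\,du,\qquad
\mathcal T_2h=-s\int_{e^{-s/10}}^\infty\Big(\frac{h(s-u)}{(s-u)^2}-\frac{h(s)}{s^2}\Big)\frac{du}{e^u-1},
\]
and
\[
\mathcal R(h)=s\Big(\log\frac{\theta}{|\ell|^2}-s+c_0+\Lambda(\al)\Big)\dot\al+s\,d\Gamma^\perp(\al)^*\beta^\perp+O(s^{-2}).
\]
The last term is independent of $h$. On $s\ge s_0$, the operator $\mathcal T_1$ has norm at most $2/3$. By \eqref{flat}, $\mathcal T_2$ has norm at most $1/5+o(1)$ as $s_0\to\infty$. Also $\mathcal R(h)=O(s^{-1}\log s)$, so $\norm{\mathcal R(h)}=o(1)$.

A variation of $h$ of norm one changes $\log|\ell|$, $\Lambda(\al)$ and $d\Gamma^\perp(\al)$ by $O(s^{-1/2})$. It changes $\dot\al$ by $O(s^{-5/2})$ and $\beta^\perp$ by $O(s^{-2})$. Hence $\mathcal R$ has Lipschitz constant $o(1)$. Since $2/3+1/5<1$, the map
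\[
h\mapsto\chi^c(s-s_0)\big(\mathcal T_1h+\mathcal T_2h+\mathcal R(h)\big)
\]
is a contraction of the unit ball. Its fixed point solves \eqref{modeq} for $s\ge s_0+2$.

To bound the derivatives, let $h_r$ be the iterates starting from $0$, and differentiate the iteration $j$ times. The $j$th derivative of $h_r$ occurs only inside $\mathcal T_2$ and in terms with an extra factor $o(1)$. Indeed, $\mathcal T_1h$ and $\al$ are smoother than $h$, and differentiating the lower limit of an integral gives a term of lower order. By induction on $j$, for every $0<\delta\le1/2$,
\[
\sup e^{-\delta s}|\p_s^jh_{r+1}|\le\tfrac14\sup e^{-\delta s}|\p_s^jh_r|+C_{j,\delta},
\]
with $s_0$ independent of $j$ and $\delta$. Thus $h=\cO(1)$.

Finally, let $(b,\cD_0b,w)$ be given by Lemma~\ref{l:rad}, and set $\xi=-\int_t^0\Xi(\al)\dot\al\,dt'$. Then $\fm=\cO(\theta^{1/10})$ by \eqref{flat}. Equation \eqref{modeq} gives $\beta^\parallel=O(s^{-2})$, which completes \eqref{sharp}.
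\end{proof}

\subsection{Higher order corrections}

Fix an irrational number $\eta\in(0,1/5)$. An \emph{increment of order $N$} is a tuple $S'=(\al',\xi',b',\gamma',w',q',v')$ with the following properties:
\begin{itemize}
\item $\al',\xi'=\cO(\theta^{1+N/2})$, with values in $V$ and $\C$;
\item $(b',\gamma',w')$ is a radiation of order $N$;
\item $q'$ and $v'$ satisfy \eqref{qv}, with values in $\C^n$ and $\R^d$.
\end{itemize}
Let $S_1=(\al,\xi,b,\gamma,w,0,0)$ be given by Lemma~\ref{l:lead}. A \emph{state} is a tuple $S$ which differs from $S_1$ by an increment of order $\eta$ and satisfies $b=\p_t\Gamma(\al)$. Every state satisfies \eqref{sharp} and $\fm[S]=\cO(\theta^{\eta/2})$. Note that $\fm[S]$ does not depend on $q$ and $v$.

\begin{lemma}\label{l:corr}
Let $S$ be a state, let $N$ be a positive integer multiple of $\eta$, and let $\mathbf c=(\mathbf c_1,\mathbf c_2)=\cO(\theta^{N/2})$ take values in $\C\oplus V$. There is an increment $S'$ of order $N$, with $q'=0$ and $v'=0$, such that $S+S'$ is a state and
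\[
\fm[S+S']-\fm[S]=\mathbf c+\cO(\theta^{(N+\eta)/2}).
\]
\end{lemma}

\begin{proof}
Let $m=\lfloor N/2\rfloor$ and fix $\kappa_0\in(m,N/2)$. We use the norms $\sup e^{\kappa s}|\cdot|$ with $\kappa_0\le\kappa<N/2$. The unknown $P$ is supported in $s\ge s_1+1$, with $s_1$ large. Put
\[
\al'=-\int_t^0P\,dt',\qquad b_P=\chi^c(s-s_1+1)\big(d\Gamma(\al)P+d^2\Gamma(\al)(\al',\dot\al)\big).
\]
The map $P\mapsto\al'/\theta$ is bounded. Since $d^2\Gamma(\al)(\cdot,\al)=0$, \eqref{sharp} shows that $P\mapsto b_P-P$ has norm $o(1)$ as $s_1\to\infty$.

Linearize the second component of $\fm$ in the direction $(\al',b_P,\cD_m^\flat b_P)$. Because $|b|+|\beta|\le C|\al|/\theta$, the result is
\[
d\Gamma(\al)^*\Big(b_P\log\frac\theta{|\ell|^2}+\cD_m^\flat b_P\Big)+O\Big(|P|+\frac{|\al'|}\theta\Big)=:s\,(P-\mathcal TP).
\]
We have $m<\kappa_0\le\kappa<N/2<m+1$. Hence \eqref{D} and \eqref{flat} show that $\mathcal T$ has norm at most $1/5+o(1)$ on $s\ge s_1$, uniformly in $\kappa$. Therefore
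\[
P=\chi^c(s-s_1)\big(\mathbf c_2/s+\mathcal TP\big)
\]
has a solution which is bounded in all these norms. Differentiating as in Lemma~\ref{l:lead} gives $P=\cO(\theta^{N/2})$.

For large $s$, the function $\p_t(\Gamma(\al+\al')-\Gamma(\al))-b_P$ is $\cO(\theta^N)$, and $N\ge(N+\eta)/2$. Cut it off for small $s$ and apply Lemma~\ref{l:rad} to it with order $N+\eta$. Apply the same lemma to $b_P$ with order $N$, and let $(b',\gamma',w')$ be the sum of the two radiations. By \eqref{flat}, $\gamma'=\cD_m^\flat b_P+\cO(\theta^{(N+\eta)/2})$. The terms neglected in the linearization are $\cO(\theta^N)$, so the second component of $\fm$ changes as required. The first component is made to change by exactly $\mathbf c_1$ by integrating the equation for $\xi'$ from $t=0$.
\end{proof}

\section{Construction of the approximate solution}\label{s:app}

We work in a trivialization over a conformal disc, in which the metric is $(1+O(|x|))|dz|^2$.

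\subsection{The ansatz and its error}

Let $S=(\al,\xi,b,\gamma,w,q,v)$ be a state, and define $U$ and $g_0$ by \eqref{bubble}, \eqref{g0} and \eqref{beta}. Our ansatz is
\begin{equation}\label{ansatz}
\begin{gathered}
\phi[S]=\exp_UW,\qquad W=W_1+W_2,\\
W_1=\chi_\infty Z\,w(z-\xi,t)-i\chi_\theta\bar\ell\,\cG g_0,\qquad W_2=\chi_\theta Zq+\Pi_Uv.
\end{gathered}
\end{equation}
We identify vectors at $\phi$ with vectors at $U$ by parallel transport along the geodesics in \eqref{ansatz}. This identification commutes with $J$. Put
\[
L_U=|\ell|^{-2}L=4\n_z\n_{\bar z},\qquad\cL=\n_t-iL_U.
\]

We need to follow the dependence on $S$. We write $F=\cO_*(\sw)$ if $F[S]=\cO(\sw)$ for every state, and
\[
F[S+S']-F[S]=\cO(R^N\sw)
\]
whenever $S$ and $S+S'$ are states and $S'$ has order $N\ge\eta$. This class obeys the same rules for products and derivatives as $\cO$.

By \eqref{sharp}, $\ang y$ is comparable to $\rho/\theta$ up to powers of $s$. On the support of $\chi_\infty$, the distance $|z-\xi|$ is comparable to $\rho$ up to powers of $s$, so $\cO'$ bounds become $\cO$ bounds there. An increment of order $N$ changes $y$ by $\cO(\theta^{N/2}\ang y)$ and $\al/|\al|$ by $\cO(\theta^{N/2})$. Hence a symbol of order $r$ in $y$, smooth and homogeneous of degree zero in $\al$, is $\cO_*((\rho/\theta)^r)$. Since $Z(\infty)$ does not depend on $\al$, we find
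\begin{equation}\label{basic}
\begin{gathered}
U,\,Z=\cO_*(1),\qquad\p_xZ=\cO_*(\theta/\rho^2),\qquad\p_tU,\ \p_tZ,\ \p_tW=\cO_*(1/\rho),\\
W_1=\cO_*(\rho),\qquad W=\cO_*(R),\qquad W=\cO(\rho)+\cO(R^{1+\eta}).
\end{gathered}
\end{equation}
Here $\p_tw$ is estimated through its equation. By Lemma~\ref{l:symbol}(1), $W$ is uniformly small near the origin.

\begin{lemma}\label{l:cut}
If $g(y,t)=\cO(\theta^{N/2}\ang y^{-3/2})$ with $N\ge0$, then $B=-i\chi_\theta\bar\ell\,\cG g$ satisfies $B=\cO(R^N\rho)$, $\p_tB=\cO(R^N/\rho)$ and
\[
\ell^{-1}g+\cL B=\ell^{-1}\chi_0\cY g+\cO(R^{N+1/2}/\rho).
\]
For $g=g_0$ and $N=0$ the same holds with $\cO_*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:inner}, $B=\cO(\theta^{(N+1)/2}\rho^{1/2})$, and $B$ is supported where $\rho\le2\sqrt\theta$. The term $\n_tB$ and the commutator of $L_U$ with $\chi_\theta$ are $\cO(\theta^{(N-1)/2}\rho^{1/2})$ on this set. The term $(1-\chi_\theta)\ell^{-1}g$ is $\cO(\theta^{(N+1)/2}\rho^{-3/2})$ and is supported where $\rho\ge\sqrt\theta$. All three are $\cO(\theta^{N/2+1/4}/\rho)$.
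\end{proof}

\begin{prop}\label{p:error}
Fix a connection form $\bA=\cO(\rho)$. Then the pair $(\bA,\phi[S])$ satisfies
\begin{gather}
e=\ell^{-1}\chi_0\cY g_0+\cL W_2+\cO_*(R^\eta/\rho),\label{err}\\
\dbar_A\phi=\dbar W+\cO_*(R^\eta),\qquad\dbar W=\cO_*(1).\label{dbar}
\end{gather}
If $S$ and $S+S'$ are states and $S'$ has order $N\ge\eta$, then $\cL W_2$ changes by
\begin{equation}\label{dW2}
\cL(\chi_\theta Zq'+\Pi_Uv')+\cO(R^{N+\eta}/\rho),
\end{equation}
where $\cL$, $Z$ and $U$ are those of $S$.
\end{prop}

\begin{proof}
\emph{The term $W_1$.} By \eqref{LZ}, the operator $\mathcal Ku=L_U(\chi_\infty Zu)-\chi_\infty Z\Delta u$ has the form
\[
\mathcal Ku=\cO_*(\theta/\rho^2)\,\p_xu+\cO_*(\theta/\rho^3)\,u.
\]
Evaluate $w$ and $w^{as}$ at $z-\xi$. From \eqref{rad} and \eqref{basic},
\[
\p_tU+\cL(\chi_\infty Zw)=\p_tU-\frac{\chi_\infty Zb}{z-\xi}-i\mathcal Kw+\cO_*(1).
\]
On the other hand $-i\Delta w^{as}=-b/(z-\xi)$, so \eqref{g0} and \eqref{was} give
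\[
\ell^{-1}g_0=\p_tU-\frac{\chi_\infty Zb}{z-\xi}-i\mathcal Kw^{as}.
\]
By \eqref{rad}, $\mathcal K(w-w^{as})=\cO_*(\sqrt\theta/\rho)$. Lemma~\ref{l:cut} now yields
\[
\p_tU+\cL W_1=\ell^{-1}\chi_0\cY g_0+\cO_*(R^{1/2}/\rho).
\]

\emph{The term $W_2$.} The section $Zq$ is holomorphic for every value of $(\al,\xi)$. So in $\dbar(\chi_\theta Zq)$ and $L_U(\chi_\theta Zq)$ at least one derivative falls on $\chi_\theta$. It follows that, for a fixed pair $(q,v)$ satisfying \eqref{qv} with exponent $N_1$ and as functions of $(\al,\xi)$,
\[
\dbar W_2=\cO_*(R^{N_1}),\qquad\n_tW_2,\ L_UW_2=\cO_*(R^{N_1}/\rho).
\]
Using this with $N_1=\eta$ and $N_1=N$, we obtain \eqref{dW2}, as well as $\dbar W=\cO_*(1)$ and $L_UW=\cO_*(1/\rho)$.

\emph{The nonlinear terms.} Let $\tau_0$ be the Euclidean tension field. For any first derivative $\p$, the Jacobi equation gives
\[
\p\phi=\p U+\n W+Q_1\p U+Q_2\n W,
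\]
where $Q_1,Q_2$ are smooth functions of $(U,W)$ vanishing to second order at $W=0$. Likewise $\tau_0(\phi)-L_UW$ is a sum of terms which are at least quadratic in $W$ and its derivatives, and which contain two spatial derivatives in total. By \eqref{basic} and the inequality $(\rho+R^{1+\eta})R\le C\rho R^\eta$, a quadratic expression in $W$ and its $\rho\p_x$-derivatives is $\cO_*(\rho R^\eta)$. Therefore
\[
\tau_0(\phi)=L_UW+\cO_*(R^\eta/\rho),\qquad\p_t\phi=\p_tU+\n_tW+\cO_*(R^\eta),\qquad\dbar\phi=\dbar W+\cO_*(R^\eta).
\]

\emph{The metric and the connection.} The conformal factor contributes $\cO(\rho)\tau_0(\phi)=\cO_*(1)$ to $e$. The connection contributes terms of the types $\bA$, $\p_xA$, $A\,\p_x\phi$ and $A^2$, with coefficients smooth in $(x,\phi)$. These are $\cO_*(1)$ as well. Since $1\le R/\rho$, this proves \eqref{err} and \eqref{dbar}.
\end{proof}

\subsection{Improvement of the error}

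\begin{lemma}\label{l:step}
Let $N$ be a positive integer multiple of $\eta$, and let $\bA=\cO(\rho)$. If $(\bA,\phi[S])$ has $e=\cO(R^N/\rho)$, then there is an increment $S'$ of order $N$ such that $S+S'$ is a state and $(\bA,\phi[S+S'])$ has $e=\cO(R^{N+\eta}/\rho)$. The defect $\ff$ changes by $\cO(R^N)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:outer}, solve $(\p_t-i\Delta)u=-\chi_\infty Z^{-1}e$ with $u=\chi_\theta q'+v_1$. Then $u=\cO(R^{N+1})$ and $\p_xu=\cO(R^N)$. By \eqref{LZ} and \eqref{basic},
\[
e+\cL(Zu)=F+\cO(R^{N+1}/\rho),\qquad F=(1-\chi_\infty)e-4i(\n_zZ)\p_{\bar z}u=\cO(R^N\theta/\rho^2).
\]
We have $(1-\chi_\theta)F=\cO(R^{N+1}/\rho)$, and $g=\ell\chi_\theta F$ is $\cO(\theta^{N/2}\ang y^{-2})$. Let $B$ be given by Lemma~\ref{l:cut} for this $g$, and put $v'=Zv_1+B$. Then $(q',v')$ satisfies \eqref{qv}, and
\[
e+\cL(\chi_\theta Zq'+v')=\ell^{-1}\chi_0\cY g+\cO(R^{N+1/2}/\rho).
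\]

By Lemma~\ref{l:moments}, $\ell^{-1}\chi_0\cY g_0=\Phi\,\fm[S]$, where the linear map $\Phi$ is $\cO_*(1/\rho)$ and is supported where $\rho\le C\theta$. Write $\ell^{-1}\chi_0\cY g=-\Phi\,\mathbf c$ with $\mathbf c=\cO(\theta^{N/2})$, and choose the remaining entries of $S'$ by Lemma~\ref{l:corr}. Since $\fm=\cO(\theta^{\eta/2})$ for every state, $\Phi\,\fm$ changes by $\Phi\,\mathbf c+\cO(R^{N+\eta}/\rho)$. The bound on the new $e$ now follows from \eqref{err} and \eqref{dW2}. The last assertion holds because $\phi$ and $\dbar_A\phi$ are $\cO_*(1)$.
\end{proof}

\begin{lemma}\label{l:gauge}
Let $N\ge0$ and $\bA=\cO(\rho)$. Suppose that $(\bA,\phi[S])$ has $e=\cO(R^{N+\eta}/\rho)$ and $\ff=\cO(R^N)$. There is a $1$-form $\bA'=\cO(R^N\rho)$, with $\p_tA'=\cO(R^N)$, such that $(\bA+\bA',\phi[S])$ has $e=\cO(R^{N+\eta}/\rho)$ and $\ff=\cO(R^{N+\eta})$.
\end{lemma}

\begin{proof}
On $r$-forms, define the homotopy operator
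\[
(\mathcal H\varpi)(x,t)=\int_0^1u^{r-1}\,\iota_{(x,t)}\varpi(ux,ut)\,du.
\]
The dilation $(x,t)\mapsto(ux,ut)$ commutes with $\theta\p_t$ and $\rho\p_x$, multiplies $\rho$ and $\theta$ by $u$, and decreases $R$. So for $r\ge2$, $a\ge0$ and $b\ge-1$, the operator $\mathcal H$ maps $\cO(R^a\rho^b)$ to $\cO(R^a\rho^{b+1})$. By \eqref{bianchi}, $d\ff=\cO(R^{N+\eta}/\rho)$. In particular the formula $\ff=d\mathcal H\ff+\mathcal Hd\ff$ is valid.

Set $\bA'=-\mathcal H\ff=\cO(R^N\rho)$. Then $\ff+d\bA'=\mathcal Hd\ff=\cO(R^{N+\eta})$, which also gives the bound on $\p_tA'$. The other new terms in $\ff$ contain $\bA'$ undifferentiated and are $\cO(R^N\rho)$. The new terms in $e$ are $\cO(R^N)$, hence $\cO(R^{N+1}/\rho)$.
\end{proof}

\begin{prop}\label{p:local}
On some half-ball there is a pair $(\bA,\phi)$ with $e,\ff=\cO(R^N)$ for all $N$, such that
\[
\bA=\cO(\rho),\qquad\p_tA=\cO(1),\qquad\phi-\phi[S],\ \p_t(\phi-\phi[S])=\cO(R^{10})
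\]
for some state $S$. It satisfies
\begin{equation}\label{key}
|D_A\phi|\le C|\ell|^{-1}\ang y^{-2}+C_\delta\rho^{-\delta},\qquad|D_A\phi|\,|\dbar_A\phi|\le C/\theta.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{l:lead} and Proposition~\ref{p:error}, the pair $(0,\phi[S_1])$ has $e=\cO(R^\eta/\rho)$ and $\ff=\cO(1)$. Applying Lemmas~\ref{l:gauge} and \ref{l:step} in turn, we obtain pairs $(\bA_j,\phi[S_j])$, $j\ge1$, with
\[
e=\cO(R^{j\eta}/\rho),\qquad\ff=\cO(R^{(j-1)\eta}).
\]
The successive differences of $\bA_j$, $\p_tA_j$, $\phi[S_j]$ and $\p_t\phi[S_j]$ are $\cO(R^{j\eta-2})$. We sum them by Lemma~\ref{l:symbol}(2) and project the resulting map to $M$ by $\pi_M$. The defects depend on these four quantities and their spatial derivatives, with the loss of a fixed power of $R$. So the sum has defects $\cO(R^N)$ for all $N$, and we take $S=S_j$ with $j$ large.

For the first bound in \eqref{key}, both $\p_xU$ and $\p_x(\chi_\theta Zq)$ are $O(|\ell|^{-1}\ang y^{-2}+1)$. The rest of $W$, the form $A$ and the difference $\phi-\phi[S]$ are $\cO(\rho)$, and Lemma~\ref{l:symbol}(1) applies to them.

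By \eqref{dbar}, $|\dbar_A\phi|\le C\theta^{-\delta}$. This proves the second bound where $|y|\ge\theta^{-1/4}$. Where $|y|\le\theta^{-1/4}$, we have $\chi_\theta=1$ and $\dbar_A\phi=\dbar W_1+\cO(\theta^{\eta/2})$. Replacing $w$ by $w^{as}$ changes $\dbar W_1$ by $\cO(\theta^{1/4})$ there. Thus \eqref{was}, the linearity of $g_0$, and \eqref{sharp} give
\[
|\dbar_A\phi|\le C\big(|\dot\al|+|\dot\xi|+|\beta|\big)\log(2+|y|)+C\theta^{\eta/4}\le Cs^{-2}\log(2+|y|).
\]
Since $|\ell|$ is comparable to $\theta s^{-2}$, the factors $s^{-2}$ cancel and the second bound follows.
\end{proof}

\subsection{Extension to the surface}\label{ss:global}

Let the data of Theorem~\ref{main2} be given. Near each $x_i$ choose a trivialization in which $A_*(x_i)=0$. Points have zero capacity in a surface, and $M$ is connected. So by a change of $(A_*,\phi_*)$ which is supported in the $\ep$-discs and is arbitrarily small in $H^1$, we may assume that
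\[
A_*=0\quad\text{and}\quad\phi_*=f_i(\infty)\quad\text{near }x_i.
\]

Near $x_i$ take the pair of Proposition~\ref{p:local} for $f=f_i$, and put $p=f_i(\infty)$. By Lemma~\ref{l:symbol}(1), $(A,\phi)$ has a limit at $t=0$ away from $x_i$, and this limit satisfies
\[
|A|+|\phi-p|\le C|x|^{1-\delta},\qquad|\p_xA|+|\p_x\phi|\le C|x|^{-\delta}.
\]
For small $r$, and then small $\theta$, replace the pair on $|x|\ge r$ by $\chi(|x|/r)\bA$ and $\exp_p(\chi(|x|/r)\exp_p^{-1}\phi)$. Extend it by the time-independent pair $(A_*,\phi_*)$. We obtain a smooth pair on $\Si\times[-T,0)$, whose limit at $t=0$ tends to $(A_*,\phi_*)$ in $H^1$ as $r\to0$.

Extend $R$ and $\rho$ so that they are comparable to $1$ away from the $x_i$. Then $e$ and $\iota_{\p_t}\ff$ are $\cO(R^\infty)$ on all of $\Si$. In this class, the derivatives $\rho\p_x$ can be replaced by ordinary ones. If the two defects are $\cO(R^\infty\theta^j)$, replace $(A,\phi)$ by
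\[
A+\int_t^0\iota_{\p_t}\ff\,dt',\qquad\pi_M\Big(\phi+\int_t^0e\,dt'\Big).
\]
The corrections are $\cO(R^\infty\theta^{j+1})$. So are the new defects, because $\p_t\phi=\cO(1/\rho)$. We sum the corrections by Borel's method with cutoffs $\chi(\theta/\ep_j)$. Then $e$ and $\iota_{\p_t}\ff$ vanish to infinite order at $t=0$, with all derivatives. The total correction is $\cO(R^\infty\theta)$, so it preserves \eqref{key} and the limit at $t=0$.

Finally, we remove $A_t$ by the gauge transformation $\mathsf g$ with $\p_t\mathsf g=-A_t\mathsf g$ and $\mathsf g(-T)=1$. It is the identity outside the discs, and it converges uniformly as $t\to0$. Since $A_t=\cO(\rho)$, differentiating the equation gives
\begin{equation}\label{gauge}
|\mathsf g-1|+|\p_x\mathsf g|\le CT^{1/2},\qquad|\p_x^2\mathsf g|\le CT^{1/4}|x|^{-1/2},\qquad|\p_x^b\mathsf g|\le C\rho^{2-|b|-\delta}\quad(|b|\ge2).
\end{equation}
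For small $T$ it therefore changes the limit at $t=0$ arbitrarily little in $H^1$.

Denote the resulting pair by $(\hat A,\hat\phi)$. It has the following two properties, the second of which comes from \eqref{key}.
\begin{itemize}
\item[(H1)] Every space-time derivative of $(\hat A,\hat\phi)$ is bounded by a power of $1/\theta$. The pair solves \eqref{red} up to an error all of whose derivatives are $O(\theta^\infty)$.
\item[(H2)] $\big\Vert|\p_{\hat A}\hat\phi|\,|\dbar_{\hat A}\hat\phi|\big\Vert_{L^\infty}+\norm{D_{\hat A}\hat\phi}_{L^3}^2\le C/\theta$.
\end{itemize}

\section{Existence of blow-up solutions}\label{s:exact}

The next result uses nothing about the approximate solution except (H1) and (H2).

\begin{thm}\label{t:stab}
Let $(\hat A,\hat\phi)$ be a smooth pair on $\Si\times[-T,0)$ satisfying {\rm(H1)} and {\rm(H2)}. Then for some $T'>0$ there is a smooth solution $(A,\phi)$ of \eqref{red} on $\Si\times[-T',0)$ such that $(A-\hat A,\phi-\hat\phi)=O(\theta^\infty)$ in $C^m(\Si)$ for every $m$.
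\end{thm}

Sobolev norms are taken with respect to a fixed smooth connection and the embedding $M\subset\R^d$. Put
\[
\bd=(A-\hat A,\phi-\hat\phi),\qquad\norm\bd_r=\norm{A-\hat A}_{H^{r-1}}+\norm{\phi-\hat\phi}_{H^r}.
\]
Fix an integer $m\ge3$ and a time $t_0<0$. Let $(A,\phi)$ be the solution of \eqref{red} with $\bd(t_0)=0$. We assume that
\begin{equation}\label{boot}
\norm{\bd(t)}_{2m}\le\theta^N
\end{equation}
on an interval $[t_1,t_0]$ close to $0$, and we improve this bound when $N$ is large. The constants $C$ and $K$ below may depend on $m$, but not on $N$, $t_0$ or $t_1$. Constants $C_N$ may also depend on $N$.

By (H1) and \eqref{cont}, $\p_t\hat\Psi=O(\theta^\infty)$. Hence
\begin{equation}\label{Psi}
|F_{\hat A}|\le C,\qquad\Psi-\hat\Psi=O(\theta^\infty)\quad\text{for }t\le t_0.
\end{equation}

\subsection{The linearized operator}

For a pair $(A,\phi)$, the linearization in $\phi$ of the second equation of \eqref{red} is
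\[
\mathcal Aw=J\big(\Delta_Aw+R^M(w,D_i\phi)D_i\phi\big)-\n_wX_{*F_A},
\]
where $\Delta_A=-\n_A^*\n_A$ and $i$ is summed over an orthonormal frame. In this section $\ang{\cdot,\cdot}$ is the real inner product.

\begin{lemma}\label{l:skew}
We have $\big|\int_\Si\ang{\mathcal Aw,w}\big|\le C\int_\Si|\p_A\phi|\,|\dbar_A\phi|\,|w|^2$.
\end{lemma}

\begin{proof}
The operator $J\Delta_A$ is skew-symmetric. So is $\n X_\zeta$, since $X_\zeta$ is a Killing field. By the $J$-invariance and the symmetries of $R^M$,
\[
\ang{R^M(w,JX)JX,Jw}=-\ang{R^M(Jw,X)X,w}=-\ang{R^M(w,X)X,Jw}.
\]
Thus $\sum_i\ang{R^M(w,D_i\phi)D_i\phi,Jw}$, as a quadratic form in $D_A\phi$, vanishes when $D_2\phi=\pm JD_1\phi$. Only the cross term between $\p_A\phi$ and $\dbar_A\phi$ remains.
\end{proof}

\subsection{Estimate of the low norm}

\begin{lemma}\label{l:low}
If $N$ is large, then \eqref{boot} implies $\norm\bd_0\le C_N\theta^{2N-K}$.
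\end{lemma}

\begin{proof}
Write $A=\hat A+a$ and $\phi=\exp_{\hat\phi}w$. In this proof all operators and coefficients are those of $(\hat A,\hat\phi)$. By \eqref{boot}, (H1) and the equations, $a$, $w$, their spatial derivatives up to order two, and $\n_tw$ are bounded by $C_N\theta^{N-K}$. Taylor's formula, applied to \eqref{red} and \eqref{Psi}, gives
\begin{equation}\label{lin}
\begin{aligned}
\p_ta&=2\n d\mu(w,\dbar\hat\phi)+2d\mu\big((\n w+X_a)^{0,1}\big)+r_1,\\
\n_tw&=\mathcal Aw-JX_{D^*a}-X_{*Da}+2J\n_{D_i\hat\phi}X_{a_i}+r_2,\\
*Da&=-d\mu(w)+r_3,
\end{aligned}
\end{equation}
where $|r_1|+|r_2|+|r_3|\le\varsigma:=C_N\theta^{2N-K}$.

Let $\zeta$ solve the linear equation
\[
\p_t\zeta=D^*(a+D\zeta),\qquad\zeta(t_0)=0,
\]
which is parabolic in the backward direction. Put $\tilde a=a+D\zeta$ and $\tilde w=w-X_\zeta$. By gauge covariance, for time-independent $\zeta$ the pair $(D\zeta,-X_\zeta)$ solves the homogeneous form of the first two equations of \eqref{lin}, up to $O(\theta^\infty)|\zeta|$. Hence $(\tilde a,\tilde w)$ solves these two equations with the additional terms $DD^*\tilde a$ and $-X_{D^*\tilde a}$ respectively, up to $O(\theta^\infty)|\zeta|$. It solves the third with the additional term $[\hat\Psi,\zeta]$.

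Set $I^2=\norm{\tilde a}_{L^2}^2+\norm{\tilde w}_{L^2}^2+\norm\zeta_{L^2}^2$. The curvature of $\hat A$ is bounded. So the Weitzenb\"ock formula, Kato's inequality and the third equation give
\begin{equation}\label{weitz}
\norm{\n\tilde a}_{L^2}+\norm{\tilde a}_{L^6}\le C\big(\norm{D^*\tilde a}_{L^2}+I+\varsigma\big).
\end{equation}
Test the first equation with $\tilde a$, integrating by parts in the term containing $\n\tilde w$. Test the second equation with $\tilde w$. The coupling terms are bounded by
\[
C\int_\Si|\tilde w|\big(|\n\tilde a|+|D\hat\phi||\tilde a|\big)\le CI\big(\norm{\n\tilde a}_{L^2}+\norm{D\hat\phi}_{L^3}\norm{\tilde a}_{L^6}\big).
\]
Lemma~\ref{l:skew}, (H2) and \eqref{weitz} now yield
\[
-\frac12\frac d{dt}I^2\le-\norm{D^*\tilde a}_{L^2}^2+\frac{CI}{\sqrt\theta}\big(\norm{D^*\tilde a}_{L^2}+I+\varsigma\big)+\frac{CI^2}\theta\le\frac{CI^2}{\theta}+C\varsigma^2.
\]
Since $I(t_0)=0$ and $C$ does not depend on $N$, Gronwall's inequality gives $I\le C_N\theta^{2N-K}$ for large $N$. Finally, $\norm w_{L^2}+\norm a_{H^{-1}}\le C\theta^{-K}I$.
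\end{proof}

\subsection{Estimate of the high norm}

\begin{lemma}\label{l:high}
If $N$ is large, then \eqref{boot} implies $\norm\bd_{2m}\le C_N\theta^{N+1}$.
\end{lemma}

\begin{proof}
Assign order $r$ to $\p_x^r\phi$ and to $\p_x^{r-1}A$. An \emph{expression of order $r$} is a polynomial in the quantities of orders $1,\dots,r$, with coefficients smooth in $(x,\phi)$. Let $Q$ denote any expression of order $2m-1$. Let $B$ denote any linear combination of the quantities of order $2m$, with coefficients smooth in $(x,\phi)$. A hat indicates evaluation at $(\hat A,\hat\phi)$. Put
\[
\varrho=\theta^{-K}\norm\bd_{2m-1/2}+O(\theta^\infty).
\]
We have $H^{1/2}\subset L^4$, and $H^1\subset L^q$ for all $q<\infty$. Together with (H1) and \eqref{boot}, this gives
\begin{equation}\label{QB}
\norm{Q-\hat Q}_{L^2}\le C\varrho,\qquad\norm{B-\hat B}_{L^2}\le C\norm\bd_{2m}+C\varrho.
\end{equation}
The first bound also holds if the coefficients of $Q$ contain derivatives of $(\hat A,\hat\phi)$. By Lemma~\ref{l:low} and interpolation,
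\[
\norm\bd_{2m-1/2}\le C\norm\bd_0^{\frac1{4m}}\norm\bd_{2m}^{1-\frac1{4m}}\le C_N\theta^{N+\frac{N-K}{4m}}.
\]
Thus $\varrho\le C_N\theta^{N+1}$ for large $N$.

Let $V_r=\n_t^{r-1}\p_t\phi$. By means of \eqref{red}, we regard $V_r$ as an expression of order $2r$. Let $E=2d\mu(\phi)\dbar_A\phi$, which has order one. Differentiating \eqref{red} gives
\[
\n_tV_1=\mathcal AV_1-JX_{D_A^*E}-X_{*D_AE}+2J\n_{D_i\phi}X_{E_i}.
\]
The terms after $\mathcal AV_1$ have order two. They are linear in the quantities of order two, with coefficients depending only on $(x,\phi)$, and the same is true of $V_1$. For $r\ge2$, the commutator $[\n_t,\mathcal A]V_{r-1}$ has order $2r-1$. Each time derivative raises the order by at most two. By induction,
\begin{equation}\label{Vm}
\n_tV_m=\mathcal AV_m+B+Q,\qquad V_m=J^m\Pi_\phi\Delta^m\phi+B_0+Q,
\end{equation}
where $B_0$ is of type $B$ and involves only $\p_x^{2m-1}A$. The expression $\hat V_m$ satisfies the corresponding identities up to $O(\theta^\infty)$.

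Put $\Theta=V_m-\Pi_\phi\hat V_m$ and $I_m^2=\norm\Theta_{L^2}^2+\norm{A-\hat A}_{H^{2m-1}}^2$. Since $\phi$ takes values in $M$, the normal part of $\Delta^m\phi$ is of type $Q$. The second identity in \eqref{Vm}, the estimate \eqref{QB} and ellipticity give
\begin{equation}\label{ell}
\norm\bd_{2m}\le CI_m+C\varrho.
\end{equation}
The difference $(\n_t-\mathcal A)(\Pi_\phi\hat V_m)-\Pi_\phi(\hat\n_t-\hat{\mathcal A})\hat V_m$ is an expression of order two in $(A,\phi)$, whose coefficients contain derivatives of $(\hat A,\hat\phi)$. It is $O(\theta^\infty)$ at $(A,\phi)=(\hat A,\hat\phi)$, so its $L^2$ norm is at most $C\varrho$. Therefore \eqref{QB}, \eqref{Vm} and \eqref{ell} imply
\[
\norm{(\n_t-\mathcal A)\Theta}_{L^2}\le CI_m+C\varrho.
\]
Since $\p_x^{2m-1}E$ is of type $B+Q$, we also have $\norm{\p_t(A-\hat A)}_{H^{2m-1}}\le CI_m+C\varrho$.

By (H2) and \eqref{boot}, $|\p_A\phi||\dbar_A\phi|\le C/\theta$. Lemma~\ref{l:skew} then gives
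\[
-\frac d{dt}I_m^2\le\frac C\theta I_m^2+C\varrho^2,\qquad I_m(t_0)=0.
\]
For large $N$ we conclude that $I_m\le C_N\theta^{N+1}$, and the lemma follows from \eqref{ell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
The norm $\norm\bd_6$ controls $E_3(A,\phi)$ on compact subintervals of $[-T,0)$. Combine Theorem~\ref{t:local}, Lemma~\ref{l:high} and a continuity argument. For every $m\ge3$ and every large $N$, we obtain $T_{m,N}>0$, independent of $t_0$, such that the solution exists and satisfies \eqref{boot} on $[-T_{m,N},t_0]$.

Let $T'=T_{3,N}$ for one such $N$. On $[-T',-T_{m,N}]$ the energy $E_3$ is bounded independently of $t_0$. So Theorem~\ref{t:local} carries the higher bounds from the time $-T_{m,N}$ to this interval. Hence all derivatives of the solutions are bounded on compact subsets of $\Si\times[-T',0)$, uniformly in $t_0$. Along a sequence $t_0\to0$ the solutions converge smoothly. The limit satisfies \eqref{boot} near $t=0$ for all $m$ and $N$.
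\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main2}]
Apply Theorem~\ref{t:stab} to the pair constructed in Section~\ref{ss:global}, and pull the solution back by $\exp(-t\Psi)$. The result solves \eqref{YMHS}. Since $\Psi$ is smooth and independent of time, this gauge transformation is smooth up to $t=0$, where it is the identity. For the same reason $*F_A=\Psi-\mu(\phi)+c$ is bounded. Statement (2) follows from Section~\ref{ss:global}.

Put $\lambda=\theta s^{-2}$. By \eqref{sharp}, $\ell/\lambda\to1$, $\nu\to0$ and $\xi/\lambda\to y_0$. Since $W=\cO(R)$, the map $\phi[S](\lambda\,\cdot,t)$ converges to $f_i(\cdot-y_0)$ in $C^\infty_{loc}$. By \eqref{gauge}, $\mathsf g(\lambda\,\cdot,t)$ converges smoothly to a constant, which we absorb into the trivialization. The rescaled connection forms tend to zero. Together with \eqref{key}, this proves (1).

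By \eqref{key}, the energy in the region $R_1\lambda\le|x|\le r$ is at most $CR_1^{-2}+Cr$. Let $t\to0$, and then let $R_1\to\infty$ and $r\to0$. Since $\E$ is conserved, this gives (3). It remains to shorten and translate the time interval.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1} and Corollary~\ref{main3}]
Take a standard curve $f$ from Lemma~\ref{l:curve}. Represent the given homotopy class by a section which equals $f(\infty)$ on a trivialized disc about a point $x_1$. In a subdisc which does not contain $x_1$, insert a copy of $f$ with the opposite orientation, and call the result $\phi_*$. Choose $A_*$ to vanish on the disc. The solution constructed above with $l=1$ is obtained from $\phi_*$, up to homotopy, by inserting $f$ at $x_1$. It therefore lies in the given class. By Theorem~\ref{t:local} it is the unique smooth solution with its initial data, and by Theorem~\ref{main2}(1) it blows up at time $T$.

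For the corollary, apply Theorem~\ref{main2} with trivial $G$. For its last assertion, take $\phi_*$ constant and $f:\CP\to\mathbb S^2$ biholomorphic, and use (2) and (3).
\end{proof}

\appendix

\section{Existence of standard rational curves}\label{a:curve}

For projective manifolds, Lemma~\ref{l:curve} is a well-known consequence of Mori's bend-and-break \cite{Mo}; see \cite[Chapter IV]{Ko}. We include a version of that argument for K\"ahler manifolds. It uses removal of singularities and Gromov compactness for holomorphic spheres \cite{MS}.

\begin{proof}[Proof of Lemma~\ref{l:curve}]
If $G$ acts nontrivially, then so does a circle subgroup, with generator $\zeta$ say. The fields $X_\zeta$ and $JX_\zeta=\n\ang{\mu,\zeta}$ generate a holomorphic $\C^*$-action. The area of an orbit is bounded by a multiple of the oscillation of $\ang{\mu,\zeta}$, so every nonconstant orbit extends to a rational curve. In both cases of the lemma, rational curves thus cover a set of positive measure.

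Call $f$ \emph{free} if $f^*TM=\bigoplus\mathscr O(a_i)$ with all $a_i\ge0$. The complex space $\mathrm{Hol}(\CP,M)$ is a countable union of smooth strata, whose tangent spaces lie in $H^0(f^*TM)$. If $f$ is not free, then $H^0(f^*TM)$ spans no fiber of $f^*TM$. So $(f,y)$ is a critical point of the evaluation map on its stratum, for every $y$. By Sard's theorem, there is a point $p$ which lies on a rational curve and lies only on free ones. By Gromov compactness, there is a rational curve $f$ of least area through $p$. Parametrize it so that $f(\infty)=p$ and $f(0)\ne p$.

The curves near $f$ which send $\infty$ to $p$ form a manifold, and they have the same area as $f$. After moving $f$ slightly, we may assume that evaluation at $0$ has constant rank near $f$. Put $p'=f(0)$. The space of curves with $\infty\mapsto p$ and $0\mapsto p'$ is then smooth at $f$, of dimension
\[
h^0(f^*TM\otimes\mathscr O(-2))=\sum_i\max(a_i-1,0).
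\]
Let $\mathscr X$ be its irreducible component through $f$. Since $df\ne0$, some $a_i$ is at least $2$. It therefore suffices to show that $\dim\mathscr X=1$.

The group $\C^*$ acts on $\mathscr X$ by reparametrization, and the quotient is compact. Indeed, a Gromov limit with the two marked points has a nonconstant component through $p$. By minimality this component carries all the area, and there is no constant component because $p\ne p'$. By the maximum principle, every invariant holomorphic function on $\mathscr X$ is constant.

In coordinates at $p'$ and $p$, choose Taylor coefficients $\kappa$ of order $r\ge1$ at $0$ and $\kappa'$ of order $r'\ge1$ at $\infty$ which do not vanish at $f$. The function $\kappa^{r'}\kappa'^{\,r}$ is invariant, so $\kappa$ never vanishes on $\mathscr X$. For any other Taylor coefficient $\kappa''$ at $0$, of order $r''$, the function $\kappa''^{\,r}/\kappa^{r''}$ is invariant and hence constant. So along any path in $\{\kappa=1\}\subset\mathscr X$ the Taylor series at $0$ does not change. It follows that $\dim\mathscr X=1$.
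\end{proof}

\section{Estimates for the free Schr\"odinger equation}\label{a:outer}

Fix a dyadic partition of unity $\vartheta_j(\theta)$, with $\vartheta_j$ supported in $4^{-j}\le\theta\le4^{2-j}$. For each $j$ we use the variables $\sz=2^jz$ and $\st=4^jt$. Bounds in these variables are understood up to a factor $C_\delta2^{\delta j}$, for every $\delta>0$. In the parabolic degree of a polynomial, $t$ counts twice.

\subsection{Proof of Lemma~\ref{l:outer}}

We cut $F$ off outside a small half-ball.

\emph{Step 1: the region $|x|^2\ge\theta$.} There $F=\cO(|x|^{N-1})$. Put $u^{(0)}=\int_0^tF\,dt'$ and $u^{(r+1)}=i\int_0^t\Delta u^{(r)}dt'$. Then $u^{(r)}=\cO(|x|^{N+1}(\theta/|x|^2)^{r+1})$. Form the Borel sum
\[
u_{far}=\sum_r\chi\Big(\frac{\theta}{\ep_r|x|^2}\Big)u^{(r)},\qquad\ep_r\le\tfrac12.
\]
It satisfies $u_{far}=\cO(R^{N+1})$ and $\p_xu_{far}=\cO(R^N)$. After subtracting $(\p_t-i\Delta)u_{far}$, we may assume that
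\[
F=\cO\big(\theta^{N/2}\rho^{-1}(\theta/R^2)^K\big)\quad\text{for all }K.
\]

\emph{Step 2: one dyadic piece.} Write $\vartheta_jF=2^{-j(N-1)}F_j(\sz,\st)$. Then $F_j$ is supported in $-16\le\st\le-1$, and
\[
|\p_\st^a\p_\sz^bF_j|\lesssim(|\sz|+2^{-j})^{-1-|b|}\ang\sz^{-K}.
\]
In particular all $\ang\sz^K\p_\st^aF_j$ are bounded in $L^2$. Let $V_j$ solve $(\p_\st-i\Delta)V_j=F_j$ with $V_j=0$ for $\st\le-16$.

By unitarity, all $\p_\st^aV_j$ are bounded in $L^2$ for $\st\le0$. By the equation they are then bounded in $H^2$. Commuting the equation with the coordinate functions shows inductively that all $\ang\sz^K\p_\st^aV_j$ are bounded in $H^2\subset C^{1-\delta}$. In particular, the oscillation of $\p_\st^aV_j$ on a ball of radius $r\in[2^{-j}/4,1]$ is $\lesssim r$. Apply interior estimates to
\[
\Delta\p_\st^aV_j=-i(\p_\st^{a+1}V_j-\p_\st^aF_j)
\]
on balls of radius $\frac14\min(1,|\sz|+2^{-j})$. By induction on $|b|$, simultaneously for all $a$,
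\begin{equation}\label{Vj}
|\p_\st^aV_j|\lesssim\ang\sz^{-K},\qquad|\p_\st^a\p_\sz^bV_j|\lesssim(|\sz|+2^{-j})^{1-|b|}\ang\sz^{-K}\quad(|b|\ge1).
\end{equation}
For $-1\le\st\le0$ the source vanishes, and all derivatives of $V_j$ are bounded.

\emph{Step 3: summation.} Put $u_j=2^{-j(N+1)}V_j(\sz,\st)$. Let $P_j$ be the Taylor polynomial of $u_j$ at $(0,0)$ of parabolic degree at most $N+1$. It solves the free equation, because $u_j$ does so near $(0,0)$. Define $u=\sum_j(u_j-P_j)$.

If $2^{-j}\ge2R$, then $u_j-P_j$ is bounded by $2^{-j(N+1)}(2^jR)^{\lfloor N\rfloor+2}$. If $2^{-j}<2R$, then $P_j$ is bounded by $2^{-j(N+1)}(2^jR)^{\lfloor N\rfloor+1}$. As $N$ is not an integer, both series converge geometrically, and their sums are $\cO(R^{N+1})$. In these terms a spatial derivative costs $R^{-1}$ and a time derivative costs $R^{-2}$. The terms $u_j$ with $2^{-j}<2R$ vanish unless $\theta\le4^{2-j}$, and they are controlled by \eqref{Vj}. Altogether, after adding $u_{far}$,
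\[
(\p_t-i\Delta)u=F,\qquad u=\cO(R^{N+1}),\qquad\p_xu=\cO(R^N).
\]

Set $q(t)=u(0,t)$ and $v=u-\chi_\theta q$. Where $|x|\le2\sqrt\theta$, integrating $\p_xu$ along rays gives $v=\cO(R^N\rho)$. Elsewhere $\rho$ is comparable to $R$, and the same bound is immediate. The bound on $\p_tv$ follows from the equation. \qed

\subsection{Proof of Lemma~\ref{l:rad}}

Put $b_j=\vartheta_jb=2^{-jN}B_j(\st)$ and
\[
w_j(z,t)=\int_0^\infty b_j(t-u)\,\frac{e^{i|z|^2/4u}-1}{z}\,du=2^{-j(N+1)}V_j(\sz,\st).
\]
On $z\ne0$ the kernel solves the free equation, and it tends to $-1/z$ as a distribution when $u\to0$. Hence $(\p_t-i\Delta)w_j=-b_j/z$. The function $V_j$ and its time derivatives have the following properties.
\begin{itemize}
\item[(a)] For $|\sz|\ge1$, $V_j$ is a symbol of order $-1$. Indeed, after the substitution $u\mapsto1/u$, the oscillatory integral is the Fourier transform of a symbol, evaluated at $|\sz|^2/4$. It therefore decays rapidly with all derivatives.
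\item[(b)] For $-1/2\le\st\le0$, $V_j$ is $\bar\sz$ times a smooth function of $(|\sz|^2,\st)$.
\item[(c)] For bounded $\sz$ and $\st\le-1/100$,
\[
V_j=\frac i4\bar\sz\Big(B_j\log\frac{|\st|}{|\sz|^2}+c_0B_j+\int_0^\infty\big(B_j(\st-u)-B_j(\st)\mathbf 1_{u<|\st|}\big)\frac{du}u\Big)+O(|\sz|^2).
\]
The same bound holds for the derivatives of the remainder under $\p_\st$ and $|\sz|\p_\sz$.
\end{itemize}
To see (c), put $r=|\sz|^2/4$ and split off $B_j(\st)\mathbf 1_{u<|\st|}$ in the integral defining $V_j$. Then use
\[
\int_0^{|\st|}\frac{e^{ir/u}-1}r\,du=i\log\frac{|\st|}r+\mathrm{const}+O(r),\qquad\Big|\frac{e^{ir/u}-1}r-\frac iu\Big|\le C\min\Big(\frac r{u^2},\frac1u\Big).
\]
Time derivatives fall on $B_j$. The Laplacian of the remainder is $-i\p_\st V_j$, so its spatial derivatives are controlled by interior estimates on balls of radius $|\sz|/2$.

As before, let $P_j$ be the Taylor polynomial of $w_j$ at $(0,0)$ of parabolic degree at most $N+1$, and put $w=\sum_j(w_j-P_j)$. By (b), $P_j$ is $\bar z$ times a polynomial of degree $m$ in $(|z|^2,t)$. For $N=0$ we have $P_j=\frac i4\bar z\int b_j\,ds$, which is summable because $b$ is integrable. The summation of Step 3, with (a)--(c), gives $w=\cO'(R^N|z|)$.

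For $|z|\ge\sqrt\theta$, the last bound in \eqref{rad} is then automatic. Let $|z|\le\sqrt\theta$, and remove from each term of the sum its leading part, of the form $\bar z(c(t)+c'(t)\log|z|)$. The remainders of the $w_j-P_j$ with $2^{-j}\ge2R$ are bounded by $|z|^3\theta^m4^{j(m+1-N/2)}$, and they sum to $\cO'(\theta^{N/2-1}|z|^3)$. The remainders of the $P_j$ with $2^{-j}<2R$ have the same total size. Only boundedly many other $w_j$ are nonzero, and by (c) their remainders are $\cO'(\theta^{(N-1)/2}|z|^2)$. This proves \eqref{rad} with some $\gamma=\cO(\theta^{N/2})$.

It remains to identify $\gamma$. Substitute $u=|\st|(e^{u'}-1)$ in (c), and regard $b_j$ as a function of $s$. The contribution of $w_j$ to $\gamma$ is
\[
c_0b_j(s)+\int_0^\infty\frac{b_j(s-u)-b_j(s)}{e^u-1}\,du+\int_0^\infty b_j(s-u)\,du.
\]
At times after the support of $b_j$ this equals $\sum_{a\ge0}\theta^a\int_\R e^{as'}b_j(s')\,ds'$. So $P_j$ contributes the terms with $a\le m$ of this series. Subtracting them and summing over $j$ gives $\gamma=\cD_mb$, with $c_m=c_0-\sum_{a=1}^m1/a$. \qed

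\end{document}
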